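\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{questi}[thmi]{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\title[Actions on the line and the circle]{The actions of finite index subgroups of $\Aut(F_n)$ on the line and the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all sufficiently large $n$, a finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has no nontrivial action on the line by orientation-preserving homeomorphisms, and acts on the circle only through finite groups. In particular, these groups are neither virtually left-orderable nor virtually circularly orderable.
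\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{left-orderable} if it has a total order preserved by left multiplication, and \emph{circularly orderable} if it has a cyclic order with the same property. For a countable group, these conditions amount to the existence of a faithful action on $\R$ and on $S^1$, respectively \cite{Ghy,Cal}. Here and below, actions on the line and the circle are by orientation-preserving homeomorphisms.

In 1994, Witte \cite{Wit} showed that for $n\ge3$ the finite index subgroups of $\mathrm{SL}_n(\Z)$ act trivially on the line and through finite groups on the circle. Deroin and Hurtado \cite{DH} later extended this to lattices in higher rank simple Lie groups with finite centre. The corresponding problem for the automorphism group of the free group $F_n$ goes back to Bridson and Vogtmann \cite{BV}. They proved that $\Aut(F_n)$ itself has no nontrivial action on the circle for $n\ge 3$, and pointed out that their method depends on torsion and does not reach subgroups of finite index.

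For those subgroups, the known results require differentiability. After the work of Farb and Franks \cite{FF}, Baik, Kim and Koberda \cite{BKK} excluded faithful $C^{1+\mathrm{bv}}$ actions on the circle for $n\ge3$, and Parwani \cite{Par} excluded faithful $C^1$ actions for $n\ge10$. Since $\Aut(F_n)$ has property (T) for $n\ge4$ \cite{KNO,KKN,Nit20}, a theorem of Navas \cite{Nav} shows that in these ranks circle actions of class $C^r$, $r>3/2$, have finite image. As far as we know, it was not decided for any $n\ge4$ whether $\Aut(F_n)$ has a left-orderable subgroup of finite index.

We settle the problem in large rank, with no assumption on the regularity or on the index.

\begin{thmi}\label{thm:main}
There is an integer $n_0$ such that, for every $n\ge n_0$ and every finite index subgroup $G$ of $\Aut(F_n)$ or of $\Out(F_n)$:
\begin{enumerate}
\item every homomorphism $G\to\Homeo_+(\R)$ is trivial;
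\item every homomorphism $G\to\Homeo_+(S^1)$ has finite image.
\end{enumerate}
\end{thmi}

\begin{cori}\label{cor:order}
Let $G$ be as in Theorem \ref{thm:main}. Then every left-orderable quotient of $G$ is trivial and every circularly orderable quotient is finite. Moreover, for every $g\ge2$, every homomorphism from $G$ to the mapping class group of the once-punctured surface of genus $g$ has finite image.
\end{cori}

\begin{rmk}
Our proof gives no value for $n_0$. Necessarily $n_0\ge4$, because a finite index subgroup of $\Aut(F_3)$ maps onto $\Z$ \cite{McC}.
\end{rmk}

Bargagnati, Bertolotti, Capovilla and Milizia \cite{BBCM} considered the degree-two bounded classes of a closed surface group that have a continuous representative at infinity. They showed that the multiples of the Euler class are the only ones whose mapping class group orbit spans a finite-dimensional space. Theorem \ref{thm:main} yields a counterpart for free groups, concerning the classes that come from circle actions.

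\begin{cori}\label{cor:euler}
Let $n\ge n_0$. If the real bounded Euler class of an action of $F_n$ on the circle is nonzero, then its $\Aut(F_n)$-orbit spans an infinite-dimensional subspace of $H^2_b(F_n;\R)$.
\end{cori}

To prove Theorem \ref{thm:main}, we encode an action of $G$ by a trilinear form on the chains of the graph of bases of $F_n$. This \emph{energy form} (Definition \ref{def:form}) is built from stationary measures, following Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}. Summing over the cosets of $G$ makes it invariant under all of $\Aut(F_n)$, and from then on the index plays no role. Theorem \ref{thm:main} is thus reduced to the following statement.

\begin{thmi}\label{thm:energy}
For all sufficiently large $n$, every energy form in rank $n$ has energy zero.
\end{thmi}

The framework of the proof is the passage to infinite rank introduced by Nitsche \cite{Nit26} for property (T), as developed by Sauer and Schesler \cite{SS}. For isometric actions on Hilbert spaces, Lemma \ref{lem:local} comes from these works, and the use of limits of generators as commuting projections comes from \cite{SS}. An energy form, however, provides a different inner product at each vertex of the graph, and the group permutes them. We therefore have no isometric action to work with.

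We handle the resulting error terms by an argument that resembles one in \cite{BBCM}. There, the iterates of a Dehn twist drive the arguments of a cocycle to fixed points of the twist, and the cocycle is shown to take the same value at those fixed points. Here we iterate averaged Nielsen twists. They drive each argument to one that is fixed by the twist (Lemma \ref{lem:fixed}), while leaving unchanged the quantity that we want to compute. The outcome, Proposition \ref{prop:twist}, plays the role that the 3-region property has in \cite{BBCM}.

Small ranks are out of reach of this method, and we leave the following question open.

\begin{questi}
Does Theorem \ref{thm:main} hold with $n_0=4$?
\end{questi}

\subsection*{Plan of the paper}
Section \ref{sec:forms} defines energy forms and constructs them from actions on the line and the circle. In Section \ref{sec:limit} we let the rank go to infinity and study how Nielsen twists act in the limit. Theorem \ref{thm:energy} is proved in Section \ref{sec:proof}. In Section \ref{sec:end} we deduce Theorem \ref{thm:main} and its corollaries.

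\section{Energy forms and one-dimensional actions}\label{sec:forms}

\subsection{Nielsen twists and the graph of bases}
Fix a basis $x_1,\dots,x_n$ of $F_n$, with $n\ge4$. A \emph{letter} is an element $a=x_i^{\pm1}$; its \emph{index} is $i$, and we write $\bar a=a^{-1}$. When we deal with sets of indices, a letter stands for its index. If $a,b$ have different indices, the \emph{(Nielsen) twist} $E_{ab}$ sends $a$ to $ab$ and fixes the letters of every other index. Then $E_{ab}^{-1}=E_{a\bar b}$, twists with disjoint pairs of indices commute, and
\begin{equation}\label{eq:comm}
[E_{ac},E_{bc}]=1,\qquad [E_{ab},E_{\bar ac}]=1
\end{equation}
whenever these twists are defined. Composing from right to left, for letters $a,b,c$ with three distinct indices we have
\begin{equation}\label{eq:rel}
E_{bc}E_{ab}=E_{ab}E_{ac}E_{bc}.
\end{equation}
The finite group $W_n$ of signed permutations of the basis satisfies $wE_{ab}w^{-1}=E_{w(a)w(b)}$, and together with the twists it generates $\Aut(F_n)$.

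Let $X_n$ be the graph with vertex set $\Aut(F_n)/W_n$, base vertex $o=W_n$, and edges $\{\gamma o,\gamma so\}$, where $\gamma\in\Aut(F_n)$ and $s$ is a twist. It is connected and regular, of finite degree $D$, and $\Aut(F_n)$ is transitive on its oriented edges. The edges leaving $o$ correspond bijectively to the twists. We denote by $e_s$ the edge from $o$ to $so$, so that $s^{-1}e_s=-e_{s^{-1}}$, and by $B_r$ the ball of radius $r$ about $o$.

Let $\partial\colon C_1\to C_0$ be the boundary map between the spaces of finite real chains of $X_n$. The \emph{mass} $m(p)$ of $p\in C_0$ is the sum of its coefficients, and $p$ is \emph{positive} if these coefficients are nonnegative.

\subsection{Energy forms}

\begin{defn}\label{def:form}
An \emph{energy form} in rank $n$ is an $\Aut(F_n)$-invariant trilinear map $\tau\colon C_1\times C_1\times C_0\to\R$ such that:
\begin{itemize}
\item[(E1)] $\tau(\cdot,\cdot;v)$ is symmetric and positive semidefinite for every vertex $v$;
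\item[(E2)] $\tau(\xi,\eta;\partial\zeta)+\tau(\eta,\zeta;\partial\xi)+\tau(\zeta,\xi;\partial\eta)=0$ for all $\xi,\eta,\zeta\in C_1$;
\item[(E3)] $\tau(\xi,\cdot;\cdot)=0$ if $\xi$ is the sum of all the edges leaving a vertex;
\item[(E4)] $\tau(e,z;v)=0$ if $z$ is a cycle and $v$ is an endpoint of the edge $e$.
\end{itemize}
Its \emph{energy} is $\tau(e,e;v)$, for any edge $e$ and any endpoint $v$ of $e$.
\end{defn}

The first lemma gives bounds that are independent of the rank.

\begin{lemma}\label{lem:bound}
If $\tau$ has energy $1$, then $\tau(e,e;v)\le(8r+1)^2$ for every edge $e$ and every vertex $v$ of $B_r$.
\end{lemma}
\begin{proof}
Let $M^2$ be the maximum of these numbers, attained at $e$ and $v$. Join an endpoint of $e$ to $v$ by a path $\zeta$ in $B_r$ with at most $2r$ edges. By (E2) and the Cauchy--Schwarz inequality at the two endpoints of $e$,
\[
M^2-1=\tau(e,e;\partial\zeta)=-2\tau(e,\zeta;\partial e)\le 8rM.\qedhere
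\]
\end{proof}

Let $s,t$ be twists with disjoint indices. They span a square with vertices $v_0=o$, $v_1=so$, $v_2=sto$, $v_3=to$ and edges $f_0=e_s$, $f_1=se_t$, $f_2=-te_s$, $f_3=-e_t$. Thus $f_i$ goes from $v_i$ to $v_{i+1}$, with $i\in\Z/4\Z$. The next identity replaces Euler's quadrilateral law, which is used in \cite{SS}.

\begin{lemma}\label{lem:square}
Set $z=\sum_i f_i$ and $\alpha=f_0+f_2-z/2$. Then
\[
\tau(e_s+e_{s^{-1}},e_t+e_{t^{-1}};o)=\sum_{i}\Big(\frac14\tau(\alpha,\alpha;v_i)+\frac1{16}\tau(z,z;v_i)\Big).
\]
\end{lemma}
\begin{proof}
Translating each corner of the square to $o$ shows that the left-hand side equals $-\sum_i\tau(f_{i-1},f_i;v_i)$. Set $g_i=f_i-z/4$. By (E4),
\[
-\tau(f_{i-1},f_i;v_i)=-\tau(g_{i-1},g_i;v_i)+\tfrac1{16}\tau(z,z;v_i).
\]
With $\beta=g_0-g_2$ and $\delta=g_1-g_3$ we have
\[
2g_0=\alpha+\beta,\quad 2g_1=\delta-\alpha,\quad 2g_2=\alpha-\beta,\quad 2g_3=-\alpha-\delta.
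\]
Expanding, and using $\partial g_i=v_{i+1}-v_i$, we find that $-4\sum_i\tau(g_{i-1},g_i;v_i)$ equals
\[
\sum_i\tau(\alpha,\alpha;v_i)-\tau(\alpha,\beta;\partial\delta)-\tau(\alpha,\delta;\partial\beta)-\tau(\beta,\delta;\partial\alpha).
\]
The last three terms cancel by (E2).
\end{proof}

\subsection{The energy form of an action}
In the case of the line, the following construction adapts the zero-drift coordinates and the area function of \cite{DKNP} from a group to a graph with finitely many orbits of vertices.

\begin{prop}\label{prop:action}
Let $G$ be a finite index subgroup of $\Aut(F_n)$. Suppose that $G$ acts on $\R$ with no global fixed point, or on $S^1$ with no invariant probability measure. Then there is an energy form in rank $n$ with positive energy.
\end{prop}
\begin{proof}
Both hypotheses pass to finite index subgroups, and $\Aut(F_n)$ is virtually torsion-free. So we may assume that $G$ acts freely on the vertices of $X_n$. It is enough to construct a $G$-invariant form $\tau_0$ that satisfies (E1)--(E4) and has $\tau_0(e,e;v)>0$ for some edge $e$ with endpoint $v$. Indeed, we can then set
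\[
\tau(\xi,\eta;p)=\sum_{G\gamma\in G\backslash\Aut(F_n)}\tau_0(\gamma\xi,\gamma\eta;\gamma p).
\]

\emph{Step 1: stationary measures.}
Consider families $\nu=(\nu_v)$ of Radon measures on the line or circle, indexed by the vertices of $X_n$, with $\nu_{gv}=g_*\nu_v$ for $g\in G$. Set $(A\nu)_v=\frac1D\sum_{w\sim v}\nu_w$. We look for a nonzero family with $A\nu=\nu$. On the circle, the Markov--Kakutani theorem gives one consisting of probability measures.

On the line, let $U$ be a bounded open interval containing $0$ and its images under a finite symmetric generating set of $G$. Orbits are unbounded in both directions and no generator carries a point across $U$, so the translates of $U$ cover $\R$. For an integer $k\ge2$, let $\delta^k$ be the family that vanishes at vertices outside $Go$ and for which $\delta_o^k$ is the Dirac mass at $k$. Define
\[
\nu^k=C_k\sum_{j\ge0}(1-1/k)^jA^j\delta^k,
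\]
with $C_k>0$ to be chosen. Then $(1-1/k)A\nu^k=\nu^k-C_k\delta^k$. Hence $\nu^k_w\le2D\nu^k_v$ for adjacent vertices, and
\[
\nu_v^k(gU)\le(2D)^{d(o,g^{-1}v)}\nu_o^k(U).
\]
In particular $\nu_o^k(U)>0$. Fix a continuous compactly supported $\varphi\ge0$ with $\varphi\ge1$ on $U$, and choose $C_k$ so that $\int\varphi\,d\nu_o^k=1$. For each $v$, the measures $\nu_v^k$ are now uniformly bounded on each compact set, and $\delta^k_v$ vanishes on any given compact set for large $k$. A vague subsequential limit is therefore a nonzero family with $A\nu=\nu$.

In both cases $\nu_w\le D\nu_v$ for adjacent vertices. So all the $\nu_v$ have the same support and the same countable $G$-invariant set of atoms. Blow up each atom to an interval, extend the action affinely to these intervals, and spread the masses uniformly over them. This preserves the hypothesis on the action, so we may assume that there are no atoms. We define $\nu_p$ for $p\in C_0$ by linearity.

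\emph{Step 2: the circle.}
For an edge $e$ from $v$ to $w$, let $c_e$ be the continuous function on $S^1$ with $dc_e=\nu_w-\nu_v$ and $\int c_e\,d\nu_v=0$. Since $\int c_e\,dc_e=0$, also $\int c_e\,d\nu_w=0$. Hence $c_{-e}=-c_e$, and $c_\xi$ is defined for every $\xi\in C_1$. Set
\[
\tau_0(\xi,\eta;p)=\int_{S^1}c_\xi c_\eta\,d\nu_p.
\]
Invariance and (E1) are clear, and (E2) is the identity $\int d(c_\xi c_\eta c_\zeta)=0$. The sum of the $c_e$ over the edges leaving $v$ is a constant of $\nu_v$-mean zero, which gives (E3). For a cycle $z$ the function $c_z$ is constant, which gives (E4). If every $c_e$ vanished on the support of the measures, it would vanish everywhere. Then all the $\nu_v$ would coincide and be $G$-invariant, which is excluded.

\emph{Step 3: coordinates on the line.}
Choose continuous nondecreasing functions $h_v$ with $dh_v=\nu_v$ and $h_{gv}\circ g=h_v$. The \emph{drift} $d_v=\sum_{w\sim v}(h_w-h_v)$ is a constant that depends only on the orbit of $v$. For an edge $e$ from $v$ to $w$ we have $h_w=f_e\circ h_v$, where $f_e$ is an increasing $D$-bi-Lipschitz bijection between the ranges. It depends only on the orbit of $e$, and $f_{-e}=f_e^{-1}$. Let $\cE$ be the finite set of orbits of oriented edges. If $t$ is interior to the range of every $h_v$, then
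\begin{equation}\label{eq:moves}
f_e(t)\neq t\quad\text{for some }e\in\cE.
\end{equation}
Otherwise the compact interval $h_v^{-1}(t)$ would be independent of $v$, and its endpoints would be fixed by $G$.

We claim that every $h_v$ is onto $\R$. Suppose that one of the $\nu_v$, and hence each of them, is finite near $-\infty$. Choosing $h_v(x)=\nu_v((-\infty,x])$ makes all the drifts vanish, so for small $t>0$
\[
\sum_{e\in\cE}\int_0^t\big(f_e(y)+f_e^{-1}(y)-2y\big)\,dy=0.
\]
By Young's inequality each integral is nonnegative, and it is zero only if $f_e(t)=t$. This contradicts \eqref{eq:moves}. The other end is treated symmetrically.

We can now define, for every $t\in\R$,
\[
\Phi_e(t)=\int_{f_e^{-1}(t)}^t\big(f_e(y)-t\big)\,dy,\qquad \Phi=\sum_{e\in\cE}\Phi_e.
\]
The bi-Lipschitz bound gives
\begin{equation}\label{eq:area}
\frac1{2D}(f_e(t)-t)^2\le\Phi_e(t)\le\frac D2(f_e(t)-t)^2.
\end{equation}
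Moreover $\Phi_e'(t)=f_e(t)+f_e^{-1}(t)-2t$, so $\Phi'=2\sum_v d_v$, where the sum is over the orbits of vertices. Being affine and nonnegative, $\Phi$ is constant, and $\sum_vd_v=0$. The image of the Laplacian of the finite connected graph $G\backslash X_n$ consists of the functions of sum zero. So, after adding suitable constants to the $h_v$, all the drifts vanish.

The function $\Phi$ is constant for this choice as well, and it is positive by \eqref{eq:moves}. By \eqref{eq:area}, the sum $\sum_{e\in\cE}(f_e(t)-t)^2$ stays between two positive constants.

\emph{Step 4: the form on the line.}
For an edge $e$ from $v$ to $w$, set $c_e=h_w-h_v$. This is a bounded function by Step 3. Taking the limit along a nonprincipal ultrafilter on the positive integers, define
\[
\tau_0(\xi,\eta;p)=\lim_N\frac1{2N}\int_{h_o^{-1}([-N,N])}c_\xi c_\eta\,d\nu_p.
\]
Since $h_v-h_o$ is bounded, replacing $h_o$ by any $h_v$ does not change the limit. So $\tau_0$ is $G$-invariant. Property (E1) is clear, (E2) holds because $c_\xi c_\eta c_\zeta$ is bounded, (E3) because the drifts vanish, and (E4) because $c_z=0$ for cycles. Finally, if $e$ starts at $v$, then $\tau_0(e,e;v)$ is the mean of $(f_e(t)-t)^2$. This is positive for some $e$, by Step 3.
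\end{proof}

\section{Action of Nielsen twists in infinite rank}\label{sec:limit}

In this section and the next we suppose that Theorem \ref{thm:energy} fails. After rescaling, there are then energy forms $\tau_n$ of energy $1$ for infinitely many $n$. We fix a nonprincipal ultrafilter $\omega$ on this set of ranks.

\subsection{The limit form}
A sequence of chains, one in each $X_n$, is \emph{bounded} if their $\ell^1$-norms are bounded and they lie in $B_r$ for some fixed $r$. For $0$-chains we also require the mass to be independent of $n$. Finitely many terms of a sequence may be ignored. By Lemma \ref{lem:bound}, $\tau=\lim_\omega\tau_n$ is defined on bounded sequences.

A bounded sequence $\xi$ of $1$-chains is \emph{null} if, for every $r$,
\[
\lim_\omega\ \max_{v\in B_r}\tau_n(\xi_n,\xi_n;v)^{1/2}=0.
\]
Equivalently, $\tau(\xi,\xi;v)=0$ for every bounded sequence $v$ of vertices. Let $\cV$ be the space of bounded sequences of $1$-chains modulo the null ones. Let $\cP$ be the space of bounded sequences of $0$-chains modulo the boundaries of null sequences. An element of $\cP$ is \emph{positive} if it has a positive representative.

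The image of $\partial\colon\cV\to\cP$ is the subspace of mass zero. Bounded sequences whose $\ell^1$-norm tends to $0$ represent $0$ in both spaces. By Cauchy--Schwarz and (E2), $\tau$ descends to $\cV\times\cV\times\cP$. It satisfies (E2), and $\tau(\cdot,\cdot;p)$ is positive semidefinite for positive $p$.

\begin{lemma}\label{lem:null}
Let $\xi\in\cV$ and $\partial\xi=p-q$, where $p,q$ are positive and have nonzero mass. If $\tau(\xi,\xi;p)=0$ or $\tau(\xi,\xi;q)=0$, then $\xi=0$.
\end{lemma}
\begin{proof}
By (E2), $\tau(\xi,\xi;\partial\xi)=0$, so both numbers vanish. For every $\zeta\in\cV$, (E2) and Cauchy--Schwarz give $\tau(\xi,\xi;\partial\zeta)=-2\tau(\xi,\zeta;p-q)=0$. As $p$ and $\partial\cV$ span $\cP$, we get $\tau(\xi,\xi;\cdot)=0$.
\end{proof}

Take a sequence of probability measures on the groups $\Aut(F_n)$, supported on elements that move $o$ by a bounded distance. It preserves null sequences, by the triangle inequality, and so acts linearly on $\cV$ and $\cP$. This action commutes with $\partial$ and preserves mass and positivity. Besides the elements of $\bigcup_n\Aut(F_n)$, we use the following operators of this kind:
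\begin{itemize}
\item $P_I$, for a finite set $I$ of indices, is the average of the elements of $W_n$ that fix $x_i$ for every $i\in I$;
\item $T_c$, for a letter $c$, is the average of all the twists of the form $E_{dc}$;
\item $R_c$ is the average of all the twists of the form $E_{cd}$.
\end{itemize}
All sets of indices below are finite. Let $K_J$ be the group generated by the twists with both indices in $J$. The operator $P_I$ commutes with $K_I$, and with $T_c$ and $R_c$ for $c\in I$.

An element $x$ of $\cV$ or $\cP$ is \emph{supported in $I$} if $P_Ix=x$, and it is then supported in every larger set. We write $\cV_I$ and $\cP_I$ for the spaces of such elements, and we call $x$ \emph{local} if it is supported in some $I$. For example, $o\in\cP_\emptyset$, and $e_s$ is supported in the pair of indices of $s$. The elements of mass zero in $\cP_I$ form $\partial\cV_I$.

\begin{lemma}\label{lem:rules}
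The following rules hold.
\begin{enumerate}
\item If $x$ is supported in $J$, then $P_Ix=P_{I\cap J}x$.
\item If two arguments of $\tau$ are supported in $I$, then applying $P_I$ to the remaining one does not change the value.
\item If $x$ is supported in $L$, $c\in L$ and $d\notin L$, then $T_cx=P_LE_{dc}x$ and $R_cx=P_LE_{cd}x$. A product of two such operators is computed in the same way, with two distinct indices $d,d'\notin L$. For instance, $R_cT_cx=P_LE_{cd}E_{d'c}x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose a representative in the image of $P_J$. Its translate by $w\in W_n$ depends only on the restriction of $w$ to the letters with index in $J$. The distributions of this restriction in the averages $P_I$ and $P_{I\cap J}$ differ by $O(1/n)$ in total variation. Rule (2) follows from the $W_n$-invariance of $\tau_n$.

In (3), $P_LE_{dc}x$ is the average of $E_{bc}x$ over all the letters $b\notin L$, which differs from $T_cx$ by $O(1/n)$. The same applies to $R_c$. For products, write
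\[
R_cT_cx=P_LR_cE_{d'c}x=P_LP_{L\cup\{d'\}}E_{cd}E_{d'c}x=P_LE_{cd}E_{d'c}x.\qedhere
\]
\end{proof}

We use these rules without further comment. The next lemma isolates the error term caused by the dependence of $\tau$ on its third argument. Given disjoint sets $I,J$, choose a permutation $w$ that fixes $I$ pointwise and sends $J$ to a set $J'$ disjoint from $J$. We write $\zeta'=w\zeta$ and $\gamma'=w\gamma w^{-1}$.

\begin{lemma}\label{lem:test}
Let $\zeta\in\cV_{I\cup J}$ satisfy $P_I\zeta=0$, and let $\gamma\in K_{I\cup J}$. Suppose that $\gamma$ commutes with $\gamma'$, that $\gamma\zeta'=\zeta'$ and $\gamma'\zeta=\zeta$, and that
\begin{equation}\label{eq:error}
\tau\big(\zeta,\zeta';(\gamma^{-1}-1)(\gamma'^{-1}-1)p\big)=0\quad\text{for every }p\in\cP_I.
\end{equation}
Then $P_I\gamma\zeta=0$.
\end{lemma}
\begin{proof}
Set $\xi=P_I\gamma\zeta=P_I\gamma'\zeta'$ and let $p\in\cP_I$. In $\tau(\gamma\zeta,\gamma'\zeta';p)$, apply $P_{I\cup J}$ to the second argument and then $P_I$ to the first. This gives
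\[
\tau(\xi,\xi;p)=\tau(\gamma\zeta,\gamma'\zeta';p)=\tau(\zeta,\zeta';\gamma^{-1}\gamma'^{-1}p).
\]
Since $P_{I\cup J}\zeta'=0=P_{I\cup J'}\zeta$, the functional $\tau(\zeta,\zeta';\cdot)$ vanishes at $p$, $\gamma^{-1}p$ and $\gamma'^{-1}p$. So $\tau(\xi,\xi;p)=0$ by \eqref{eq:error}. For an arbitrary $p\in\cP$ we get $\tau(\xi,\xi;p)=\tau(\xi,\xi;P_Ip)=0$, hence $\xi=0$.
\end{proof}

\subsection{Twists away from the support}

\begin{lemma}\label{lem:local}
Let $I\cap J=\emptyset$ and $k\in K_J$. Then
\[
k\xi=\xi\quad(\xi\in\cV_I),\qquad kp-p=m(p)(ko-o)\quad(p\in\cP_I).
\]
Moreover, $P_\emptyset e_s=0$ for every twist $s$, and for every letter $b$
\begin{equation}\label{eq:bary}
(R_b+R_{\bar b}+T_b+T_{\bar b})\,o=4o.
\end{equation}
\end{lemma}
\begin{proof}
The identity $P_\emptyset e_s=0$ is (E3). Let $\sigma_{ij}$ be the sum of the eight edges $e_s$ for which $s$ has indices $\{i,j\}$. Let $\kappa_0,\kappa_1,\kappa_2$ be the values of $\tau_n(\sigma_{12},\cdot;o)$ at $\sigma_{12},\sigma_{13},\sigma_{34}$. They have modulus at most $64$, and (E3) gives
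\[
\kappa_0+2(n-2)\kappa_1+\binom{n-2}2\kappa_2=0.
\]
By Lemma \ref{lem:square}, $\kappa_2$ is a sum of sixteen nonnegative terms. It follows that $\kappa_1\le0$ and that each of those terms tends to $0$.

Let $s,t$ be twists with disjoint indices; all such pairs are conjugate under $W_n$. In the notation of Lemma \ref{lem:square}, the chain $\eta=e_s-te_s=\alpha+z/2$ has $\tau(\eta,\eta;v_i)=0$ for every $i$. Hence $te_s=e_s$ in $\cV$, by Lemma \ref{lem:null}.

Now let $t\in K_J$ be a twist and let $\xi\in\cV_I$ be represented in $B_r$. Every edge of $B_r$ has the form $\gamma e_s$, where $\gamma$ is a product of at most $r$ twists. The operator $P_I$ replaces $\gamma$ and $s$ by random conjugates. With probability $1-O(1/n)$, uniformly in the edge, the at most $2r+2$ indices involved avoid those of $t$. In that event $(t-1)\gamma e_s=\gamma(t-1)e_s$ is a translate of $-\eta$ by an element that moves $o$ by at most $r$. So $(t-1)\xi$ is null. This proves the first formula, and the second follows because $p-m(p)o\in\partial\cV_I$.

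For \eqref{eq:bary} we may take $b=x_1$. The element $\xi=P_{\{1\}}\sigma_{12}$ has $\tau(\xi,\xi;o)=\lim_\omega\kappa_1\le0$ and $\partial\xi=2(R_b+R_{\bar b}+T_b+T_{\bar b})o-8o$. By Lemma \ref{lem:null}, $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:away}
Let $I\cap J=\emptyset$ and $k\in K_J$. Then $P_Ikx=P_Ix$ for every local element $x$ of $\cV$ or $\cP$. Moreover, if $s,t$ are twists with disjoint indices and $q\in\cP$ is local of mass zero, then $\tau(e_s,e_t;q)=0$.
\end{lemma}
\begin{proof}
We may assume that $k$ is a twist and, after enlarging $J$, that $x$ is supported in $I\cup J$. Suppose first that $x\in\cV$. Since $k$ fixes $P_Ix$, we may also assume that $P_Ix=0$. We apply Lemma \ref{lem:test} with $\gamma=k$ and $\zeta=x$. Its hypotheses follow from Lemma \ref{lem:local}; in particular, \eqref{eq:error} holds because $k$ fixes $(k'^{-1}-1)p\in\partial\cV_{I\cup J'}$. This proves the claim in $\cV$, and hence for elements of $\cP$ of mass zero. Finally, $P_I(ko-o)=\partial P_\emptyset e_k=0$.

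For the second statement, write $q=\partial\zeta$ with $\zeta$ local, and let $I$ be the pair of indices of $s$. As $t$ fixes $e_s$,
\[
\tau(e_s,\zeta;\partial e_t)=\tau(e_s,t^{-1}\zeta-\zeta;o)=\tau\big(e_s,P_I(t^{-1}\zeta-\zeta);o\big)=0.
\]
Symmetrically $\tau(e_t,\zeta;\partial e_s)=0$, and we conclude by (E2).
\end{proof}

\subsection{Iterating a twist}
We now iterate the averaged twists. The iteration becomes stationary after one step.

\begin{lemma}\label{lem:idem}
We have $T_c^2=T_c$ on the local elements of $\cV$ and $\cP$, and $R_c^2=R_c$ on the local elements of $\cV$.
\end{lemma}
\begin{proof}
Let $x$ be supported in a set $L$ containing $c$, and let $a,b\notin L$ have distinct indices. Put $k=E_{ab}$. Relation \eqref{eq:rel} gives $E_{ac}E_{bc}=k^{-1}E_{bc}k$ and $E_{ca}E_{cb}=kE_{ca}k^{-1}$. By Lemma \ref{lem:away},
\[
T_c^2x=P_LE_{bc}kx,\qquad R_c^2x=P_LE_{ca}k^{-1}x.
\]
If $x\in\cV$, then $kx=x$ and we are done. If $x\in\cP$, we get
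\[
T_c^2x=T_cx+m(x)\,\partial P_LE_{bc}e_k.
\]
Apply Lemma \ref{lem:test} with $I=L$, $J=\{a,b\}$, $\gamma=E_{bc}$ and $\zeta=e_k$. Condition \eqref{eq:error} holds by the second part of Lemma \ref{lem:away}, and the other hypotheses by \eqref{eq:comm} and Lemma \ref{lem:local}. So $P_LE_{bc}e_k=0$.
\end{proof}

Set $\Pi_c=T_cT_{\bar c}$. By \eqref{eq:comm}, the operators $T_c$, $T_{\bar c}$ and all the twists $E_{ac}$ commute with each other. Hence, on local elements, every word in $T_c,T_{\bar c}$ that involves both of them equals $\Pi_c$. The elements $\Pi_c\zeta$ are our analogue of the attracting fixed points of a Dehn twist.

\begin{lemma}\label{lem:fixed}
If $\zeta\in\cV_L$, $c\in L$ and $a\notin L$, then $E_{ac}\Pi_c\zeta=\Pi_c\zeta$.
\end{lemma}
\begin{proof}
Set $\eta=\Pi_c\zeta$ and let $p\in\Pi_c\cP_L$. Both are supported in $L$ and fixed by $T_c$ and $T_{\bar c}$. So for $s=E_{ac}^{\pm1}$ we have
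\begin{align*}
\tau(s\eta,\eta;p)&=\tau(P_Ls\eta,\eta;p)=\tau(\eta,\eta;p),\\
\tau(s\eta,s\eta;p)&=\tau(\eta,\eta;P_Ls^{-1}p)=\tau(\eta,\eta;p).
\end{align*}
Therefore $\tau(s\eta-\eta,s\eta-\eta;p)=0$ for both signs. Set $\xi=E_{ac}\eta-\eta$. Translating the identity for $s=E_{ac}^{-1}$ by $E_{ac}$, we obtain
\[
\tau(\xi,\xi;p)=\tau(\xi,\xi;E_{ac}p)=0.
\]
We can write $\partial\zeta$ as a difference of two positive elements of $\cP_L$ of nonzero mass: take positive and negative parts, add multiples of $o$ to make their mass constant, and apply $P_L$. Thus $\partial\eta=p_1-p_2$, with $p_1,p_2\in\Pi_c\cP_L$ positive of nonzero mass, and
\[
\partial\xi=(E_{ac}p_1+p_2)-(E_{ac}p_2+p_1).
\]
Lemma \ref{lem:null} gives $\xi=0$.
\end{proof}

We can now treat twists that meet the support. In each of the two cases below, we move an argument to a fixed point of the twist without changing the quantity to be computed.

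\begin{prop}\label{prop:twist}
Let $b,c\notin L$ be letters with distinct indices, and let $x$ be an element of $\cV_{L\cup\{b\}}$ or of $\partial\cV_{L\cup\{b\}}$. Then
\[
P_{L\cup\{c\}}E_{cb}\,x=P_{L\cup\{c\}}E_{bc}\,x=P_Lx.
\]
\end{prop}
\begin{proof}
It suffices to treat $x=\zeta\in\cV_{L\cup\{b\}}$. Set $I=L\cup\{c\}$, so that $P_I\zeta=P_L\zeta$.

Let $\eta$ be local, and choose $d$ outside a set that supports $\eta$ and contains $I\cup\{b\}$. By Lemma \ref{lem:away}, $P_IT_b\eta=P_IE_{db}\eta=P_I\eta$, and the same holds for $T_{\bar b}$. Hence $P_I\Pi_b\eta=P_I\eta$. Using Lemma \ref{lem:fixed} we get
\[
P_IE_{cb}\zeta=P_I\Pi_bE_{cb}\zeta=P_IE_{cb}\Pi_b\zeta=P_I\Pi_b\zeta=P_I\zeta.
\]

Now let $\gamma=E_{bc}$. Since $\gamma$ fixes $P_L\zeta$, we may assume that $P_L\zeta=0$. We apply Lemma \ref{lem:test} with $J=\{b\}$, so that $\gamma'=E_{b'c}$. By \eqref{eq:comm} and Lemma \ref{lem:local}, only \eqref{eq:error} needs to be checked.

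Set $M=I\cup\{b,b'\}$ and take $d\notin M$. The twist $E_{dc}$ fixes $\zeta$ and $\zeta'$. So for every $q\in\cP_M$,
\[
\tau(\zeta,\zeta';q)=\tau(\zeta,\zeta';E_{dc}q)=\tau(\zeta,\zeta';T_cq).
\]
The same holds for $T_{\bar c}$, and therefore $\tau(\zeta,\zeta';q)=\tau(\zeta,\zeta';\Pi_cq)$. For $q=(\gamma^{-1}-1)(\gamma'^{-1}-1)p$ with $p\in\cP_I$, we have
\[
\Pi_cq=(\gamma^{-1}-1)\,\Pi_c(\gamma'^{-1}-1)p.
\]
This vanishes by Lemma \ref{lem:fixed}, because $(\gamma'^{-1}-1)p\in\partial\cV_{I\cup\{b'\}}$ and $b\notin I\cup\{b'\}$.
\end{proof}

\section{Proof of Theorem \ref{thm:energy}}\label{sec:proof}

Our aim is to show that every twist fixes $o\in\cP$. Write $u(\gamma)=\gamma o-o$, and for a letter $a$ set
\[
\rho_a=R_ao-o,\qquad \theta_a=T_ao-o.
\]
These elements have mass zero and are supported in $\{a\}$. We first express the displacement of a twist in terms of them, and then we prove that they vanish.

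Throughout the section, $a,b,c$ are letters with three distinct indices, and
\[
r=E_{ac},\qquad s=E_{ab},\qquad t=E_{bc}.
\]
Relations \eqref{eq:comm} and \eqref{eq:rel} give
\begin{equation}\label{eq:rst}
ts=str,\qquad s^{-1}t=rts^{-1}.
\end{equation}

\begin{lemma}\label{lem:formula}
The twist $E_{ac}$ fixes $o+\rho_a+\theta_c$. Moreover, $R_a\rho_a=0$ and $T_c\theta_c=0$.
\end{lemma}
\begin{proof}
Applying the second relation in \eqref{eq:rst} to $o$, we get
\[
u(s^{-1})+s^{-1}u(t)=u(r)+r\,u(t)+rt\,u(s^{-1}).
\]
We apply $P=P_{\{a,c\}}$, which commutes with $r$ and fixes $u(r)$. We have $Pu(s^{-1})=\rho_a$ and $Pu(t)=\theta_c$. Proposition \ref{prop:twist}, first with $L=\{c\}$ and then with $L=\{a\}$, gives $Ps^{-1}u(t)=\theta_c$ and $Pt\,u(s^{-1})=\rho_a$. Hence
\begin{equation}\label{eq:formula}
u(r)=(1-r)(\rho_a+\theta_c),
\end{equation}
which is the first statement.

Now apply $P_{\{a\}}$ to \eqref{eq:formula}. By Proposition \ref{prop:twist} with $L=\emptyset$, we have $P_{\{a\}}(1-r)\theta_c=0$. We are left with $\rho_a=(1-R_a)\rho_a$. Finally, $T_c\theta_c=0$ by Lemma \ref{lem:idem}.
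\end{proof}

\begin{lemma}\label{lem:commute}
The operators $R_b,R_{\bar b},T_b,T_{\bar b}$ restrict to commuting idempotents on $\cP_{\{b\}}$.
\end{lemma}
\begin{proof}
The space $\cP_{\{b\}}$ is spanned by $o$ and $\partial\cV_{\{b\}}$, so the four operators are idempotent by Lemmas \ref{lem:idem} and \ref{lem:formula}. By \eqref{eq:comm}, $R_b$ commutes with $R_{\bar b}$ and $T_b$ commutes with $T_{\bar b}$. Since $b$ is an arbitrary letter, it remains to show that $R_b$ commutes with $T_{\bar b}$ and with $T_b$.

Let $P=P_{\{b\}}$ and $p\in\cP_{\{b\}}$. By \eqref{eq:rst} and Lemma \ref{lem:away},
\[
T_{\bar b}R_bp=Ps^{-1}tp=Prts^{-1}p=Pts^{-1}p=R_bT_{\bar b}p.
\]
If $p$ has mass zero, then $rp=p$, and so $R_bT_bp=Ptsp=Pstp=T_bR_bp$.

We are left with $R_b$ and $T_b$ at the point $o$. Set $q=o+\rho_a+\theta_c$. By Lemmas \ref{lem:formula} and \ref{lem:local}, $r$ fixes $q$, $s$ fixes $q+\theta_b$, and $t$ fixes $q+\rho_b$. The first fact gives $tsq=stq$, that is, $(1-t)(1-s)q=(1-s)(1-t)q$. The other two turn this into
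\[
(1-t)(1-s)\theta_b=(1-s)(1-t)\rho_b.
\]
Applying $P$ gives $(1-R_b)(1-T_b)\theta_b=(1-T_b)(1-R_b)\rho_b$. As $T_b\theta_b=R_b\rho_b=0$, this reads $(1-R_b)\theta_b=(1-T_b)\rho_b$, which is the identity $R_bT_bo=T_bR_bo$.
\end{proof}

We now finish the proof of Theorem \ref{thm:energy}. By Lemma \ref{lem:commute}, $\cP_{\{b\}}$ is the direct sum of the joint eigenspaces of $R_b,R_{\bar b},T_b,T_{\bar b}$, and all their eigenvalues are $0$ or $1$. By \eqref{eq:bary}, the sum of these operators sends $o$ to $4o$, so each of them fixes $o$. Thus $\rho_b=\theta_b=0$ for every letter $b$, and \eqref{eq:formula} gives $\partial e_r=u(r)=0$ in $\cP$.

By the definition of $\cP$, there is a null sequence $\xi$ such that $e_r-\xi$ is a sequence of cycles. By (E4),
\[
1=\tau(e_r,e_r;o)=\tau(e_r,\xi;o)=0.
\]
This contradiction proves the theorem.\qed

\section{Orderability and bounded Euler classes}\label{sec:end}

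Fix $n_0\ge4$ such that the conclusion of Theorem \ref{thm:energy} holds for every $n\ge n_0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By taking preimages, it is enough to consider $G\le\Aut(F_n)$. Suppose that $G$ acts nontrivially on $\R$. A component of the complement of its fixed set is an invariant open interval with no global fixed point. Proposition \ref{prop:action} then contradicts Theorem \ref{thm:energy}. This proves (1). In particular, the finitely generated group $G$ does not map onto $\Z$, so its abelianization is finite.

Now let $G$ act on $S^1$. By Proposition \ref{prop:action} and Theorem \ref{thm:energy}, it preserves a probability measure $\mu$. The rotation number is therefore a homomorphism $G\to\R/\Z$ \cite{Ghy}, and its kernel $G_0$ has finite index. Each element of $G_0$ has a fixed point and preserves $\mu$, so it fixes the support of $\mu$ pointwise. Cutting the circle at a point of this support gives an action of $G_0$ on the line, which is trivial by (1).
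\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
Countable left-orderable groups embed in $\Homeo_+(\R)$, and countable circularly orderable groups embed in $\Homeo_+(S^1)$. The mapping class group of a once-punctured surface of genus at least two also embeds in $\Homeo_+(S^1)$, by Nielsen's action on the circle at infinity (see \cite{MW}).
\end{proof}

For the last corollary, let $e(\phi)\in H^2_b(F_n;\R)$ denote the real bounded Euler class of an action $\phi$ of $F_n$ on the circle. We use two known facts.
\begin{itemize}
\item If $e(\phi)\ne0$, then $\phi$ is semiconjugate to a minimal action that finitely covers a minimal strongly proximal action $\psi$. So $e(\psi)$ is a nonzero multiple of $e(\phi)$. The centralizer of $\psi(F_n)$ in $\Homeo_+(S^1)$ is trivial. This is due to Ghys and Margulis; see \cite[Proposition 3.2, Theorem 3.5 and Corollary 3.6]{Bur}.
\item The class of a minimal strongly proximal action has norm $1/2$, and the classes of two nonconjugate such actions are at distance $1$ \cite[Theorem 1.3]{Bur}.
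\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor:euler}]
Let $\psi$ be as above, and suppose that the classes $e(\psi\circ\gamma)$, for $\gamma\in\Aut(F_n)$, span a finite-dimensional space. A bounded $1$-separated subset of such a space is finite, so the actions $\psi\circ\gamma$ fall into finitely many conjugacy classes. Hence the automorphisms $\gamma$ for which $\psi\circ\gamma$ is conjugate to $\psi$ form a finite index subgroup $G$.

For $\gamma\in G$ the conjugating homeomorphism is unique, because the centralizer is trivial. We obtain a homomorphism $G\to\Homeo_+(S^1)$. It maps the inner automorphisms onto the infinite group $\psi(F_n)$, contradicting Theorem \ref{thm:main}.
\end{proof}

\end{document}
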